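\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathfrak p}
\newcommand{\Mah}{\mathsf M}

\title{Snowflake embeddings and nonlinear type of metabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finitely generated metabelian group $G$ we determine the set of $\theta\in(0,1)$ for which $(G,d^\theta)$ biLipschitz embeds into a Hilbert space. This set is $(0,1)$, $(0,\frac12]$, or empty, and each case is characterized algebraically. The first case is equivalent to finite Nagata dimension, to Markov type 2, and to the absence of Hamming cubes. In the last case $G$ is not even sketchable. The planar lamplighter group falls in the last case, which answers two questions of Antonelli, Caputo, Cavallucci, Nalon, Naor, and Wald. We also characterize the finitely presented metabelian groups that biLipschitz embed into $L_1$.
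\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gartland, Randrianantoanina, and Randrianarivony \cite{GRR} proved that several properties which differ in general coincide for lamplighter spaces. Among them are finite Nagata dimension, Markov type 2, the absence of Hamming cubes, and the embeddability of all snowflakes into Hilbert space. The planar lamplighter group $\Z_2\wr\Z^2$ has none of these properties. Antonelli, Caputo, Cavallucci, Nalon, Naor, and Wald \cite{ACC} proved that even its $\frac12$-snowflake does not embed into Hilbert space, and so solved the problem of Naor and Peres \cite{NP11} about its embeddability into $L_1$. They asked \cite[\S1.2]{ACC} whether a snowflake of its zero section with a smaller exponent embeds, and whether the zero section is sketchable.

We answer both questions negatively, as one case of a classification of all finitely generated metabelian groups. Groups carry word metrics, and a \emph{snowflake} of $(X,d)$ is a space $(X,d^\theta)$ with $0<\theta<1$. By the \emph{Krull dimension} of a metabelian group $G$ we mean that of the $\Z[G/[G,G]]$-module $[G,G]$. The remaining definitions are in \S\ref{sec:prelim}.

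\begin{theorem}\label{thm:main}
For a finitely generated metabelian group $G$ the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item A finite index subgroup of $G$ is isomorphic to a subgroup of $H\times(\Z\wr\Z)^k$, where $k\ge0$ and $H$ is finitely generated and metabelian of Krull dimension at most $1$.
\item $(G,d^{1/2})$ biLipschitz embeds into a Hilbert space.
\item Some snowflake of $G$ biLipschitz embeds into a Hilbert space.
\item $G$ is sketchable.
\item $[G,G]$ is sketchable in the metric induced from $G$.
\end{enumerate}
\end{theorem}

Condition (ii) says that $G$ is biLipschitz equivalent to a space whose distance is a kernel of negative type. It holds whenever $G$ embeds into $L_1$. Our second theorem carries the equivalences of \cite{GRR} listed above over to metabelian groups.

\begin{theorem}\label{thm:type}
For a finitely generated metabelian group $G$ the following are equivalent.
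\begin{enumerate}[label=(\roman*)]
\item $G$ has Krull dimension at most $1$.
\item $G$ has no subgroup $A\wr\Z$ with $A$ infinite.
\item All snowflakes of $G$ biLipschitz embed into a Hilbert space.
\item $G$ has finite Nagata dimension.
\item $G$ has Markov type $2$.
\item $G$ has nontrivial Enflo type.
\item The Hamming cubes do not embed into $G$ with bounded distortion.
\end{enumerate}
\end{theorem}

Earlier cases include polycyclic groups \cite{HP}, wreath products with finite lamps \cite{BDL,GRR}, and $\Z\wr\Z$ \cite{NP08}. Jacoboni \cite{Jac} showed that Krull dimension one is also the threshold for large return probabilities. She used wreath-like subgroups to do so, as we do.

\begin{cor}\label{cor:tri}
For a finitely generated metabelian group $G$, the set $\Theta(G)$ of $\theta\in(0,1)$ such that $(G,d^\theta)$ biLipschitz embeds into a Hilbert space is $(0,1)$, $(0,\frac12]$, or $\emptyset$. The middle case does not occur if $G$ is finitely presented or if $[G,G]$ is torsion.
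\end{cor}

The group $\Z_2\wr\Z^2$ has Krull dimension $2$, and its zero section contains its commutator subgroup. Hence the zero section is not sketchable and none of its snowflakes embeds into Hilbert space. The same two conclusions hold for Baumslag's finitely presented group \cite{Bau}
\[
\langle a,s,t\mid [s,t]=[a,a^t]=1,\ a^s=aa^t\rangle\cong\Z[x^{\pm1},(1+x)^{-1}]\rtimes\Z^2 .
\]
In particular this group does not embed into $L_1$. More generally, we have the following.

\begin{theorem}\label{thm:L1}
Let $G$ be a finitely presented metabelian group, or any finitely generated metabelian group with $\Theta(G)\neq(0,\frac12]$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $G$ biLipschitz embeds into $L_1$.
\item $G$ has Krull dimension at most $1$, and no nonabelian simply connected nilpotent Lie group embeds quasi-isometrically into $G$.
\end{enumerate}
If $[G,G]$ is torsion, these conditions hold exactly when the Krull dimension is at most $1$, and then $G$ biLipschitz embeds into a finite product of trees.
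\end{theorem}

Only one Lie group needs to be tested in (ii). It is computed from $G$ in the proof of Proposition~\ref{prop:structure}. We do not settle the remaining case.

\begin{problem}
Which metabelian groups with $\Theta(G)=(0,\frac12]$ embed into $L_1$?
\end{problem}

\subsection{The key ingredients}
As in \cite{ACC}, we compare two random lamp configurations one character at a time. The inequality of \cite{ACC} compares a random cross with a weighted sum over many different distances, and it gives no obstruction for $\theta<\frac12$. Our inequality (Theorem~\ref{thm:key}) compares just two distances: that of a random curve of length $O(n)$, and that of random grids which all need tours of length about $n\sqrt{\log n}$. The curve oscillates slightly at every scale, in the spirit of the unpredictable paths of \cite{BPP,HM}. The proof is a second moment estimate.

In a general metabelian group the lamps satisfy relations, so word length is not the length of a tour. We recover the traveling salesman lower bound for random grids by an entropy count (Lemma~\ref{lem:tour}). In characteristic zero the entropy comes from Mahler measure, as in the work of Lind, Schmidt, and Ward \cite{LSW}. The positive direction of Theorem~\ref{thm:main} rests on an integer form (Lemma~\ref{lem:diff}) of the dual of Whitney's theorem on bounded differences \cite{Whi}.

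\subsection{Organization}
Section~\ref{sec:prelim} contains background and a criterion for nonsketchability. Theorem~\ref{thm:type} is proved in \S\ref{sec:one}. The obstructions are in \S\ref{sec:neg}. In \S\ref{sec:pos} we show that there are no others, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:tri}. Theorem~\ref{thm:L1} is proved in \S\ref{sec:L1}.

\section{Preliminaries}\label{sec:prelim}

Constants in $\lesssim$, $\asymp$, and $O(\cdot)$ may depend on the group and on fixed algebraic choices, but never on a scale. We write $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Nagata dimension and type}
A metric space has \emph{finite Nagata dimension} if, for some $C$ and all $s>0$, it has a cover by sets of diameter at most $Cs$ such that each set of diameter less than $s$ meets at most $C$ of them. Trees have this property and finite products preserve it \cite{LS}. Connected solvable Lie groups with left invariant Riemannian metrics have it too \cite{HP}. Pulling back covers shows that it passes to quasi-isometrically embedded finitely generated groups.

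Finite Nagata dimension implies that all snowflakes embed into Hilbert space \cite[\S5]{NSi}. It also implies Markov type 2 \cite{DLP}. Markov type 2 implies nontrivial Enflo type \cite{NSc}, which excludes Hamming cubes of bounded distortion. The definitions of these types, recalled in \cite[\S2]{GRR}, are not otherwise needed. The cubes are also excluded if a snowflake with $\theta>\frac12$ embeds into Hilbert space \cite{Enf}. We use the following converse of Bourgain, Milman, and Wolfson, in the form given in \cite[\S4.1]{Men}.

\begin{theorem}[\cite{BMW}]\label{thm:BMW}
If the Hamming cubes do not embed into $X$ with bounded distortion, then there are $k\geq2$ and $\tau<1$ such that every $\phi:\{0,1\}^k\to X$ satisfies
\[
\E_\epsilon\, d(\phi(\epsilon),\phi(\epsilon+\mathbf 1))^2\le\tau^2k\sum_{i=1}^k\E_\epsilon\, d(\phi(\epsilon),\phi(\epsilon+e_i))^2 .
\]
\end{theorem}

By Schoenberg's classical theorems, the $\frac12$-snowflake of $L_1$ and all snowflakes of Hilbert space embed isometrically into Hilbert space. For the embeddings of groups considered here, additive errors can be removed by adding a copy of the discrete metric as one more coordinate.

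\subsection{Sketches}
A metric space $X$ is \emph{sketchable} if there are $s,D$ with the following property. For each $\rho>0$ there is a random pair of maps $\sigma:X\to\{0,1\}^s$ and $R:\{0,1\}^s\times\{0,1\}^s\to\{0,1\}$ such that $\E R(\sigma(x),\sigma(y))$ is at least $\frac23$ when $d(x,y)\le\rho$, and at most $\frac13$ when $d(x,y)>D\rho$. Hilbert space is sketchable; see \cite{AKR}. Hence so is every space with a snowflake that embeds into it.

The next lemma is a version of a Fourier argument of Andoni and Krauthgamer \cite{AK}.

\begin{lemma}\label{lem:crit}
Let $M$ be an abelian group with an invariant metric, and let $|u|=d(0,u)$. Let $X_n,Y_n$ be finitely supported symmetric random elements of $M$. Suppose that $|X_n|\le\ell_n$, that $|Y_n|/\ell_n\to\infty$ in probability, and that for some $C$, all $n$, and all characters $\chi$ of $M$,
\begin{equation}\label{eq:char}
\E\chi(X_n)\ge0,\qquad 1-\E\chi(Y_n)\le C\,(1-\E\chi(X_n)).
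\end{equation}
Then $M$ is not sketchable.
\end{lemma}

\begin{proof}
Suppose that $s,D$ are as in the definition. Fix an integer $T>6C2^{s/2}$ and take a sketch at scale $T\ell_n$. Then $\E R(\sigma(x),\sigma(y))=\langle\alpha(x),\alpha'(y)\rangle$, where
\[
\alpha(x)=(\mathbf 1_{\sigma(x)=v})_{v\in\{0,1\}^s},\qquad \alpha'(y)=(R(v,\sigma(y)))_{v\in\{0,1\}^s}
\]
have norms at most $1$ and $2^{s/2}$ in $L_2(\PP;\ell_2)$. Let $F(u)$ be the average of $\langle\alpha(x),\alpha'(x+u)\rangle$ over $x$ with respect to an invariant mean on $M$. This is a matrix coefficient of a unitary representation. So $F(u)=\int\chi(u)\,d\nu(\chi)$ for a complex measure $\nu$ of norm at most $2^{s/2}$.

Let $S$ be a sum of $T$ independent copies of $X_n$, independent of $Y_n$. Then
\[
\tfrac13-o(1)\le \E F(S)-\E F(S+Y_n)\le C2^{s/2}\max_{0\le t\le1}t^T(1-t)<\tfrac16 ,
\]
a contradiction for large $n$.
\end{proof}

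\subsection{Metabelian groups}
Let $G$ be finitely generated and metabelian. Put $M=[G,G]$ and choose a subgroup $Q\cong\Z^d$ of finite index in $G/M$. Replacing $G$ by the preimage of $Q$, while keeping $M$, we get
\[
0\to M\to G\to Q\to1,
\]
where $M$ is a finitely generated module over the Noetherian ring $\Z Q$.

The \emph{support} of $M$ is the set of primes containing its annihilator. The \emph{dimension} of a prime $\p$ is the Krull dimension of $\Z Q/\p$. It equals the transcendence degree of this domain in positive characteristic, and the transcendence degree plus one in characteristic zero. Finitely generated modules of dimension zero are finite. If $Q$ is replaced by a finite index subgroup, the primes in the support are replaced by their contractions, which have the same dimensions.

Fix $a\in M$. If $g\in\Z Q$ is supported on a path of length $\ell$ starting at the identity, then
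\begin{equation}\label{eq:tour}
|ga|\lesssim\ell+\|g\|_1 .
\end{equation}
Indeed, one follows a lift of the path, inserts powers of $a$, and retraces the lift. Next, if $t\in G$ and $\pi$ is a $\Z Q$-linear map defined on $M$, then $\beta(g)=\pi([t,g])$ satisfies
\begin{equation}\label{eq:cocycle}
\beta(gh)=\beta(g)+g\beta(h),\qquad \beta|_M=(t-1)\pi .
\end{equation}

For $W\le Q$ with $Q/W\cong\Z$, let $\p_W$ be the ideal generated by $\{w-1:w\in W\}$. Thus $\Z Q/\p_W\cong\Z[x^{\pm1}]$. The following condition will turn out to be equivalent to those of Theorem~\ref{thm:main}.
\begin{enumerate}[label=(L)]
\item For some choice of $Q$, every prime of dimension at least $2$ in the support of $M$ has the form $\p=\p_W$ and satisfies $\p M_\p=0$.
\end{enumerate}

\section{Krull dimension, Nagata dimension, and Hamming cubes}\label{sec:one}

\subsection{Groups of Krull dimension at most one}
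The use of valuations and locally compact envelopes in the next proof is standard; compare \cite{CT}.

\begin{prop}\label{prop:structure}
Let $G$ have Krull dimension at most $1$. There is a simply connected nilpotent Lie group $\mathcal N$ that embeds quasi-isometrically into $G$, such that $G$ embeds quasi-isometrically into a finite product of
\begin{itemize}
\item $\mathcal N$,
\item simplicial trees,
\item groups $V\rtimes\R^d$, where $q\in\R^d$ acts on a Euclidean space $V$ by $e^{\lambda(q)}u(q)$, with $\lambda\neq0$ linear and $u$ a unipotent representation.
\end{itemize}
If $M$ is torsion, then $\mathcal N$ is abelian and there are no factors of the third kind.
\end{prop}

\begin{proof}
\emph{Step 1: splitting.} Let $\p_i$ be the primes of dimension $1$ in the support, and let $M_i$ be the image of $M$ in $M_{\p_i}$. The kernel and cokernel of $M\to\bigoplus M_i$ vanish at every $\p_i$, so they are finite. The fraction field $K_i$ of $\Z Q/\p_i$ is a global field. Let $\chi_i:Q\to K_i^\times$ be the natural map. Shrinking $Q$ beforehand, we may assume that all $\chi_i(Q)$ are torsion-free.

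Let $M'$ be the sum of the $M_i$ with $\chi_i\ne1$, and let $M''$ be the remaining summand, or $0$ if there is none. Then $P=G/\ker(M\to M'')$ is torsion-free and nilpotent. Choose $t$ outside the kernels of all nontrivial $\chi_i$. Multiplication by $t-1$ on $M'$ is injective with finite cokernel. Therefore \eqref{eq:cocycle}, applied to $M\to M'$, gives a homomorphism $G\to M'\rtimes P$ with finite kernel and finite index image.

\emph{Step 2: an envelope.} Consider a summand $M_i$ of $M'$ of characteristic zero. The image of $\QQ Q$ in $\operatorname{End}(M_i\otimes\QQ)$ is a local Artinian algebra, so it contains a copy of its residue field $K_i$. Thus $M_i\otimes\QQ$ is a $K_i$-vector space on which $q$ acts by $\chi_i(q)u(q)$, with $u$ unipotent.

Let $S$ consist of the archimedean places of $K_i$ and the places $v$ with $|\chi_i|_v\not\equiv1$. Put $V_v=(M_i\otimes\QQ)\otimes_{K_i}(K_i)_v$. The ring $\Z Q/\p_i$ has finite index in its integral closure, which is the ring of $S$-integers. So it is a cocompact lattice in $\prod_{v\in S}(K_i)_v$. Filtering $M_i\otimes\QQ$ by the powers of $\p_i$, we see that $M_i$ is a cocompact lattice in $\bigoplus_{v\in S}V_v$.

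Consequently $G$ is quasi-isometric to the compactly generated group
\[
\Big(V_0\oplus T\oplus\bigoplus V_v\Big)\rtimes P .
\]
Here $T$ is the torsion part of $M'$, the space $V_0$ is the sum of all $V_v$ with $|\chi_i|_v\equiv1$, and the last sum runs over the other $V_v$. This group embeds quasi-isometrically into the product of $V_0\rtimes P$, $T\rtimes Q$, and the groups $V_v\rtimes Q$. Indeed, the projections are Lipschitz, and the coordinates can be written one at a time, retracing the path in $P$ after each.

In each archimedean $V_v$, use as generators a ball that is invariant under scalars of modulus one. Replacing $\chi_i$ by its modulus then leaves the Cayley graph unchanged. Hence $V_v\rtimes Q$ is quasi-isometric to a factor of the third kind. Likewise, the retract $V_0\rtimes P$ is quasi-isometric to $\mathcal N=V_0\rtimes_uP_\R$, where $P_\R$ is the Malcev completion. If $M$ is torsion, there are no $V_v$ and $P=Q$.

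\emph{Step 3: trees.} Let $E$ be $T$ or a nonarchimedean $V_v$. Suppose that $E$ is the union of a decreasing sequence of subgroups $E(c)$, $c\in\Z$, with $qE(c)=E(c+\lambda(q))$ for a nonzero homomorphism $\lambda:Q\to\Z$. Then $E\rtimes Q$ acts on the tree with vertex set $\bigsqcup_cE/E(c)$. An element $e\in E$ moves the vertex $E(0)$ by $2h(e)$, where $h(e)=\min\{c\ge0:e\in E(-c)\}$. So $E\rtimes Q$ embeds quasi-isometrically into a product of $Q$ and trees, provided that finitely many such heights satisfy
\begin{equation}\label{eq:height}
|e|\lesssim1+\sum_h h(e).
\end{equation}

For $E=V_v$, the group $u(Q)$ is bounded and so preserves a lattice over the valuation ring. Let $E(c)$ be this lattice multiplied by the $c$-th power of a uniformizer. Conjugation by a contracting element gives \eqref{eq:height}.

For a finitely generated torsion module $E$ and any $\lambda\neq0$, let $E(c)$ be spanned by the translates of a fixed finite generating set by all $q$ with $\lambda(q)\ge c$. The resulting height satisfies $h_\lambda(e)\lesssim1+|e|$. If $E'$ is a submodule, then $E'\cap E(0)$ is finitely generated over the Noetherian ring $\Z[\{q:\lambda(q)\ge0\}]$. Hence the heights of $E'$ and $E$ agree on $E'$ up to an additive constant. It follows that \eqref{eq:height} for $E'$ and $E/E'$ implies \eqref{eq:height} for $E$: lift a short word from the quotient, and then write the difference in $E'$.

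By a prime filtration, we are reduced to a one-dimensional domain $E=\Z Q/\p$ of characteristic $p$. Let $S$ be the finite set of valuations of its fraction field that are nonzero on $Q$. Use their restrictions to $Q$ as the $\lambda$'s, and note that $v(e)\ge-h_v(e)$. Choose $x\in Q$ with $v(x)\ne0$ for all $v\in S$. Then $E$ is integral over $\F_p[x^{\pm1}]$, hence free of finite rank. If all heights of $e$ are at most $c$, then $x^ce$ is integral over $\F_p[x]$ and $x^{-c}e$ is integral over $\F_p[x^{-1}]$. Both integral closures are finitely generated modules. So the coordinates of $e$ in a fixed basis only involve $x^j$ with $|j|\le c+O(1)$, and \eqref{eq:tour} gives \eqref{eq:height}.
\end{proof}

\subsection{Hamming cubes from wreath subgroups}
In the next statement the subgroup may be arbitrarily distorted.

\begin{prop}\label{prop:cubes}
If a finitely generated group $G$ has a subgroup $A\wr\langle t\rangle\cong A\wr\Z$ with $A$ infinite, then the Hamming cubes embed into $G$ with bounded distortion.
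\end{prop}

\begin{proof}
Otherwise take $k,\tau$ from Theorem~\ref{thm:BMW}. Fix a finite set $B\subset A$. Let $f,f'$ be independent uniform $B$-valued configurations on $[0,n)$, and put $F(n)=(\E\,d(f,f')^2)^{1/2}$. Divide $[0,kn)$ into $k$ blocks of length $n$ and sample two independent configurations on each. Choosing one of the two in every block defines a random map $\{0,1\}^k\to G$. Theorem~\ref{thm:BMW} gives
\[
F(kn)\le\tau k\,\big(F(n)+2kn|t|\big).
\]
Thus $\limsup_iF(k^i)/k^i\le2k|t|/(1-\tau)$, whatever $B$ is. Balls in $G$ grow at most exponentially, so $\liminf_nF(n)/n\gtrsim\log|B|$, with a constant independent of $B$. This is a contradiction for large $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Proposition~\ref{prop:structure} gives (i)$\Rightarrow$(iv). The chains (iv)$\Rightarrow$(v)$\Rightarrow$(vi)$\Rightarrow$(vii) and (iv)$\Rightarrow$(iii)$\Rightarrow$(vii) were recalled in \S\ref{sec:prelim}. Proposition~\ref{prop:cubes} gives (vii)$\Rightarrow$(ii).

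If (i) fails, then $M$ contains a copy of a domain $\Z Q/\p$ of dimension at least $2$. In characteristic zero some $x\in Q$ is transcendental in this domain, so $G\supset\Z\wr\Z$. In characteristic $p$ some $x,y\in Q$ are algebraically independent, so $G\supset\F_p[y^{\pm1}]\wr\Z$. In both cases (ii) fails.
\end{proof}

\section{Obstructions to snowflake embeddings}\label{sec:neg}

\subsection{Key technical result}
Let $n=2^J$ with $J$ large, and let $\Omega=[0,n)^2\cap\Z^2$. Let $L$ be the power of two in $[n\sqrt J,2n\sqrt J)$. Let $\mathcal M$ be the set of powers of two in $[n^{2/3},n^{3/4}]$, so that $|\mathcal M|\asymp J$. For $m\in\mathcal M$ put $r=r(m)=m^2/L$. This is a power of two, and
\begin{equation}\label{eq:sizes}
r\ge n^{1/4},\qquad m/r\ge n^{1/4}.
\end{equation}

\emph{The random grid $\Lambda$.} Choose uniformly an $m\in\mathcal M$, a dyadic square $B\subset\Omega$ of side $m$, and a coset of $r\Z^2$. Let $\Lambda$ be the intersection of $B$ with this coset.

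\emph{The random graph $\gamma$.} For $0\le k<J$ put $a_k=\lceil2^k/J\rceil$. To each dyadic interval $I\subset[0,n)$ of length $2^k$ attach a uniform variable $U_I\in\{0,\dots,a_k-1\}$. Let $U$ be uniform in $[-n,n)\cap\Z$. All these variables are independent. Set
\[
h(x)=U+\sum_{I\ni x}U_I,\qquad \gamma=\{(x,h(x)):0\le x<n\}\cap\Omega .
\]
Note that
\begin{equation}\label{eq:amp}
\sum_{l\le k}(a_l-1)<2^{k+1}/J\le2a_k .
\end{equation}
In particular $0\le h(x)-U\le n$, so each point of $\Omega$ lies in $\gamma$ with probability exactly $1/(2n)$. The total variation of $h$ is at most $\sum_k2^{-k}n(a_k-1)\le n$. Hence $\gamma$ always lies on a path of length $O(n)$ from the origin.

For a function $w$ and a set $A$ we write $w(A)=\sum_{z\in A}w(z)$.

\begin{theorem}\label{thm:key}
There is an absolute constant $C$ such that, for all large $J$ and all $w:\Omega\to[0,1]$,
\[
\E\min\{1,w(\Lambda)\}\le C\,\E\min\{1,w(\gamma)\}.
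\]
\end{theorem}

\begin{proof}
By concavity, the left side is at most $\eta:=\E_{m,B}\min\{1,w(B)/r^2\}$. For $m\in\mathcal M$ define $\mu_m$ on each dyadic square $B$ of side $m$ by
\[
\mu_m=\frac{r\,w}{\max\{w(B),r^2\}},
\]
and by zero outside $\Omega$. Then $\mu_m\le w/r$ and $\mu_m(B)=r\min\{1,w(B)/r^2\}\le r$. Put $Z_m=\mu_m(\gamma)$, $z_m=\E Z_m$, and $Z=\sum_mZ_m$. The numbers $r(m)$ are distinct powers of two, all greater than $1$. Therefore
\begin{equation}\label{eq:first}
Z\le w(\gamma),\qquad \E Z=\frac{|\mathcal M|\,n}{2L}\,\eta\gtrsim\sqrt J\,\eta .
\end{equation}

We claim that $\E Z^2\lesssim\sqrt J\,\E Z$. Let $\rho_k(m)$ be the supremum of $\mu_m(R)/a_k$ over rectangles $R$ whose base is a dyadic interval of length $2^k$ and whose height is $2a_k$. Counting the points of $R$, and then the dyadic squares that meet $R$, we get
\begin{equation}\label{eq:rho}
\begin{aligned}
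\rho_k(m)&\le\frac{2^{k+1}}r,\\
\rho_k(m)&\le\frac r{a_k}\Big(\frac{2^k}m+1\Big)\Big(\frac{2a_k}m+2\Big)\lesssim\frac{2^k+Jm}L+\frac{Jr}{2^k}.
\end{aligned}
\end{equation}

Fix $m'\le m$, put $r'=r(m')$, and expand $\E Z_mZ_{m'}$ as a sum over pairs of points. Let $E_k$ be the contribution of the pairs whose first coordinates lie in the two different halves of a dyadic interval of length $2^{k+1}$. Fix the first point $z$, and let $I$ be the half that does not contain its first coordinate. Condition on all variables except $U_I$. This decides whether $z\in\gamma$. As $U_I$ varies, the graph over $I$ runs through $a_k$ disjoint vertical translates. By \eqref{eq:amp} they all lie in one rectangle of height $2a_k$. Thus $E_k\le z_m\rho_k(m')$, and by symmetry $E_k\le z_{m'}\rho_k(m)$. By \eqref{eq:rho},
\[
E_k\lesssim z_m\frac{2^k+Jm'}L+\min\Big\{\frac{z_{m'}2^k}r,\ \frac{z_mJr'}{2^k}\Big\}.
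\]
Two points of $\gamma$ with the same first coordinate coincide. Such pairs contribute at most $\min\{z_{m'}/r,z_m/r'\}\le\sqrt{z_mz_{m'}r'/r}$.

Now sum over $k$. We have $J^2m'\lesssim n$, $\sum_k\min\{\alpha2^k,\beta2^{-k}\}\lesssim\sqrt{\alpha\beta}$, and $\sqrt{r'/r}=m'/m$. Hence
\[
\E Z_mZ_{m'}\lesssim\frac nL\,z_m+\sqrt J\,\frac{m'}m\,(z_m+z_{m'}).
\]
Summing over $m'\le m$ gives $\E Z^2\lesssim(Jn/L+\sqrt J)\,\E Z\lesssim\sqrt J\,\E Z$, as claimed.

So $\E Z^2\le K\,\E Z$ for some $1\le K\lesssim\sqrt J$. Since $\min\{1,Z\}\ge\frac Z{2K}-\frac{Z^2}{4K^2}$, we get $\E\min\{1,Z\}\ge\E Z/(4K)$. The theorem now follows from \eqref{eq:first}.
\end{proof}

\subsection{A traveling salesman bound in the presence of relations}

\begin{prop}\label{prop:planar}
Suppose that the support of $M$ contains a prime $\p$ of dimension $2$ such that the image of $Q$ in the units of $D=\Z Q/\p$ has rank at least $2$. Then $M$ is not sketchable.
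\end{prop}

We keep these hypotheses throughout this subsection. Choose $x,y\in Q$ as follows. In characteristic $p$, take them algebraically independent in $D$. In characteristic zero, take $x$ transcendental and $x,y$ multiplicatively independent in $D$. We identify $(i,j)\in\Z^2$ with $x^iy^j$.

The kernel of $\Z[x^{\pm1},y^{\pm1}]\to D$ is a prime of height one, hence a principal ideal $(f)$. Let $\Mah(f)=\exp\int_{\mathbb T^2}\log|f|$ be its Mahler measure. Then $\Mah(f)>1$. This is clear if $f=p$. In general, an integer Laurent polynomial of Mahler measure one is, up to a unit, a product of cyclotomic polynomials in monomials \cite{Boyd}. Multiplicative independence rules this out.

\begin{lemma}\label{lem:entropy}
\begin{enumerate}[label=(\alph*)]
\item For fixed $C$, the elements of $\Z Q$ with support in a given ball of radius $Cr$ and with $\ell_1$-norm at most $e^r$ have $e^{O(r^2)}$ images in $D$.
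\item There are $c>0$ and a bounded symmetric integer random variable $\xi$ with $\PP(\xi=0)\ge\frac12$ such that the following holds. If $B\subset\Z^2$ is a square of side $m$ and the $\xi_z$ are independent copies of $\xi$, then $\sum_{z\in B}\xi_zz$ takes each value in $D$ with probability at most $e^{-cm^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $D_0$ be $\F_p[x,y]$ or $\Z[x]$, according to the characteristic. The fraction field of $D$ has a finite basis over that of $D_0$, which we take to contain $1$. The matrices of the generators of $Q$ and their inverses have a common denominator $\Delta\in D_0$. We may center the ball at the identity. After multiplication by one power $\Delta^{O(r)}$, the elements in question have coordinates in $D_0$ of degree $O(r)$. In characteristic zero their coefficients are $e^{O(r)}$. In both cases there are $e^{O(r^2)}$ possibilities.

(b) Put $\vartheta(b)=\sum_{j\in\Z}e^{-b^2j^2}$. Choose $j_0$ with $\Sigma:=\sum_{|j|\le j_0}e^{-j^2}>\vartheta(\Mah(f))$. Let $\PP(\xi=j)=e^{-j^2}/\Sigma$ for $|j|\le j_0$. Note that $\Sigma<2$.

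Extreme degrees in each variable add under multiplication. So the multiples of $f$ supported in $B$ lie in a lattice $\mathcal L$ spanned by at most $m^2$ translates $zf$. Order these translates lexicographically. If $g$ is a real Laurent polynomial with lexicographically leading coefficient $1$, then $\Mah(g)\ge1$ by Jensen's formula, and so $\|gf\|_2\ge\Mah(gf)\ge\Mah(f)$. Thus all Gram--Schmidt lengths of our basis are at least $\Mah(f)$.

By Poisson summation, $\sum_je^{-(bj+t)^2}\le\vartheta(b)$ for every real $t$. Summing over one basis coefficient at a time, we obtain $\sum_{g\in g_0+\mathcal L}e^{-\|g\|_2^2}\le\vartheta(\Mah(f))^{m^2}$ for every $g_0$. The probability in question is therefore at most $(\vartheta(\Mah(f))/\Sigma)^{m^2}$.
\end{proof}

By Nakayama's lemma there is a nonzero $\Z Q$-linear map from $M$ to the fraction field of $D$, and hence to $D$. So \eqref{eq:cocycle}, with $t$ a lift of $x$, gives a cocycle $\beta:G\to D$ and an $a\in M$ with $\beta(a)\ne0$.

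\begin{lemma}\label{lem:tour}
There is $\delta>0$ such that $\PP\big(|\sum_{z\in\Lambda}\xi_zza|\le\delta L\big)\to0$ as $J\to\infty$, uniformly over the possible grids $\Lambda$.
\end{lemma}

\begin{proof}
Fix $\Lambda$, with parameters $m,r$, and let $0<\delta<1$. Put $g=\sum_{z\in\Lambda}\xi_zz$, and let $p_0$ be the probability in the statement. Set $k=\lfloor\delta L/r\rfloor+1\le\delta m^2/r^2+1$.

A word of length at most $\delta L$ traces a path in $Q$. Tile $Q$ by cubes of side $r$, and record the cubes visited at times $0,r,\dots,(k-1)r$, letting the path stay at its endpoint once it ends. Call this sequence the \emph{itinerary} of the word. There are $e^{O(k)}$ itineraries. So there is one itinerary $\Gamma$ such that, with probability at least $p_0e^{-O(k)}$, the element $ga$ is represented by such a word with itinerary $\Gamma$. In that event the cocycle identity shows that $g\beta(a)=\beta(ga)$ is the image of an element of $\Z Q$ of norm $O(L)$, supported within distance $O(r)$ of $\Gamma$.

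Take independent copies $g_u$ of $g$ for $u\in[0,r)^2\cap\Z^2$, and let $\tilde g=\sum_uug_u$. The translates of $\Lambda$ by these $u$ tile a square of side $m$, so Lemma~\ref{lem:entropy}(b) applies to $\tilde g$. With probability at least $(p_0e^{-O(k)})^{r^2}$, the event above occurs for every $g_u$. Then $\tilde g\beta(a)$ is the image of an element supported in $k$ fixed balls of radius $O(r)$. Its norm is $O(Lr^2)$, which is at most $e^r$ by \eqref{eq:sizes}. By Lemma~\ref{lem:entropy}(a), this confines $\tilde g\beta(a)$ to a fixed set of size $e^{O(kr^2)}$. As $D$ is a domain,
\[
(p_0e^{-O(k)})^{r^2}\le e^{O(kr^2)}e^{-cm^2}.
\]
Hence $p_0\le\exp(O(k)-cm^2/r^2)$, with constants independent of $\delta$. For small $\delta$ this tends to zero by \eqref{eq:sizes}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:planar}]
Let $X_n=\sum_{z\in\gamma}\xi_zza$ and $Y_n=\sum_{z\in\Lambda}\xi_zza$. By \eqref{eq:tour}, $|X_n|\lesssim n$. By Lemma~\ref{lem:tour}, $|Y_n|/n\to\infty$ in probability.

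Given a character $\chi$, put $w(z)=1-\E\chi(\xi za)$. This lies in $[0,1]$, because $\xi$ is symmetric and $\PP(\xi=0)\ge\frac12$. We have $\E\chi(X_n)=\E\prod_{z\in\gamma}(1-w(z))$, and likewise for $Y_n$ and $\Lambda$. For any set $A$,
\[
\tfrac12\min\{1,w(A)\}\le1-\prod_{z\in A}(1-w(z))\le\min\{1,w(A)\}.
\]
So Theorem~\ref{thm:key} gives \eqref{eq:char}, and Lemma~\ref{lem:crit} applies.
\end{proof}

\subsection{A unipotent obstruction}

\begin{prop}\label{prop:unip}
If $\p=\p_W$ is minimal in the support of $M$ and $\p M_\p\ne0$, then $M$ is not sketchable.
\end{prop}

\begin{proof}
A power of $\p$ annihilates $M_\p$. Hence there are $a\in M$ and $y\in W$ such that $\p^2a=0$ in $M_\p$, while $e=(y-1)a$ is nonzero there. Multiplying $a$ by an element outside $\p$, we arrange that $\p^2a=0$ in $M$. Then $e$ has annihilator $\p$, and $(y^b-1)a=be$ for all $b\in\Z$. Let $x\in Q$ generate $Q/W$.

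Let $b,b_1,\dots,b_n$ be uniform in $[-n,n]\cap\Z$. Let $\epsilon_1,\dots,\epsilon_n$ take the values $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. All these variables are independent. Put
\[
X_n=b\sum_i\epsilon_ix^ie=(y^b-1)\sum_i\epsilon_ix^ia,\qquad Y_n=\sum_ib_ix^ie .
\]
Then $|X_n|\lesssim n$ by \eqref{eq:tour}. The element $Y_n$ is uniform on a set of size $(2n+1)^n$, so $|Y_n|/n\to\infty$ in probability.

For a character $\chi$ and $j\in\Z$, let $\psi(j)=\frac14\sum_i|1-\chi(jx^ie)|^2$. Then
\[
1-\E\chi(Y_n)\le2\min\{1,\E\psi(b)\},\qquad 0\le\E\chi(X_n)\le\E e^{-\psi(b)}.
\]
The function $\sqrt\psi$ is even and subadditive. Let $j_0\in[0,n]$ maximize it on $[-n,n]$. For each $j\in[j_0-n,n]$, one of $\psi(j)$ and $\psi(j_0-j)$ is at least $\psi(j_0)/4$. Thus $\psi(b)\ge\psi(j_0)/4$ with probability at least $\frac14$. This gives \eqref{eq:char}, and Lemma~\ref{lem:crit} applies.
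\end{proof}

\begin{theorem}\label{thm:nec}
If $M$ is sketchable, then \textup{(L)} holds.
\end{theorem}

\begin{proof}
A finitely generated domain of dimension at least $3$ has a quotient domain of dimension $2$ and positive characteristic. In any such quotient of $\Z Q$, the image of $Q$ has rank at least $2$. Proposition~\ref{prop:planar} therefore shows that $M$ has dimension at most $2$. It also shows that the finitely many primes of dimension $2$ in the support have characteristic zero, and that modulo each of them the image of $Q$ has rank one. After shrinking $Q$, each of these images is generated by one transcendental element. So these primes have the form $\p_W$, and Proposition~\ref{prop:unip} completes the proof.
\end{proof}

\section{Embeddings and the main characterization}\label{sec:pos}

\subsection{Finite differences along short paths}
Fix $s\ge1$ and put $E(p,b)=X^p(X^b-1)^s$ for $(p,b)\in\Z^2$. The \emph{cost} of $u\in\Z[X^{\pm1}]$ is the least value of $n+\sum|c_i|$ over all representations
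\[
u=\sum_{i=0}^{n-1}c_iE(p_i,b_i),\qquad c_i\in\Z,
\]
in which $(p_i,b_i)_{i=0}^n$ is a nearest neighbor path that starts and ends at the origin. Cost is subadditive.

\begin{lemma}\label{lem:diff}
If $u\in\Z[X]$ is divisible by $(X-1)^s$, and both $\deg u$ and $\|u\|_1$ are at most $R$, then $u$ has cost $O_s(R)$.
\end{lemma}

\begin{proof}
We first prove a statement over $\R$. For each integer $\rho\ge1$ there is a set $\mathcal E$ of points with nonnegative coordinates, lying on a path of length $O_s(\rho)$ from the origin, with the following property. Every real polynomial $u$ of degree less than $s\rho$ that is divisible by $(X-1)^s$ is a real combination of the $E(p,b)$ with $(p,b)\in\mathcal E$, whose coefficients have $\ell_1$-norm $O_s(\|u\|_1)$.

Let $\alpha_j$ be the values at $1$ of the Lagrange basis polynomials for the nodes $0,B,\dots,(s-1)B$. Fix the integer $B$ so large that $\sum_{j\ge1}|\alpha_j|\le\frac12$. The polynomial $\Phi(X)=X-\sum_{j\geq0}\alpha_jX^{jB}$ is divisible by $(X-1)^s$. On $\R[X]/(X^\rho-1)$, the operator $T:X^b\mapsto\sum_{j\ge1}\alpha_jX^{jBb}$ has $\ell_1$-norm at most $\frac12$. So $u\equiv(1-T)v$ with $\|v\|_1\le2\|u\|_1$. Then $u-\sum_{0\le b<\rho}v_b\Phi(X^b)$ is congruent to a constant, and evaluation at $1$ shows that the constant is zero. This difference is therefore $(X^\rho-1)u_1$. Here $u_1$ is divisible by $(X-1)^{s-1}$, has degree $O_s(\rho)$, and has norm $O_s(\|u\|_1)$.

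Repeat the argument with $u_1$. After $s$ steps we have
\[
u=\sum_{0\le i<s}(X^\rho-1)^i\sum_{0\le b<\rho}v_{i,b}\Phi(X^b)+(X^\rho-1)^su_s .
\]
Expanding, we only use terms $E(i\rho+lb,b)$ with $i,l=O_s(1)$ and $b<\rho$, and terms $E(p,\rho)$ with $p=O_s(\rho)$. Their parameters lie on $O_s(1)$ segments, which proves the statement.

Now let $u$ be as in the lemma. Let $K$ be a constant to be chosen, assume $R\ge K$, and put $\rho=\lceil R/K\rceil$. Division gives $u=(X^\rho-1)^sv+u'$ with $\deg u'<s\rho$ and $\|v\|_1+\|u'\|_1=O_{s,K}(R)$. The first term costs $O_{s,K}(R)$. Expand $u'$ over $\R$ as above, and round the coefficients down to integers. The rounded combination also costs $O_{s,K}(R)$.

What remains is an integer polynomial divisible by $(X-1)^s$. It is a combination of $O_s(\rho)$ terms with coefficients in $[0,1)$. So its degree and norm are at most $C_s\rho$, where $C_s$ does not depend on $K$. With $K=4C_s$, both are at most $R/2$. Iterate and sum the geometric series. When $R<K$, division by $(X-1)^s$ gives a representation of bounded cost.
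\end{proof}

\subsection{An undistorted embedding}

\begin{theorem}\label{thm:suff}
If \textup{(L)} holds, then a finite index subgroup of $G$ is isomorphic to an undistorted subgroup of $H\times(\Z\wr\Z)^k$, where $H$ is finitely generated and metabelian of Krull dimension at most $1$.
\end{theorem}

\begin{proof}
Take $Q$ as in (L), with $G/M=Q$. Let $M_0$ be the largest submodule of $M$ of dimension at most $1$. Let $\mathcal W$ be the finite set of those $W$ for which $\p_W$ is in the support. In Steps 1--3 we fix $W\in\mathcal W$ and write $\p=\p_W$.

\emph{Step 1: maps to $\Z\wr\Z$.} Let $G_W$ be the preimage of $W$, so that $G=G_W\rtimes\langle x\rangle$. The $\QQ[x^{\pm1}]$-module $G_W^{\rm ab}\otimes\QQ$ is finitely generated, so its quotient by torsion is free. Choose $a_1,\dots,a_l\in G_W$ representing a basis. Multiplying the coordinate functionals by an integer $\kappa>0$, we get equivariant homomorphisms
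\[
\beta_i:G_W\to\Z[x^{\pm1}],\qquad\beta_i(a_j)=\kappa\delta_{ij}.
\]
Each of them extends to a homomorphism $G\to\Z\wr\Z$.

If $u\in M$ is nonzero in $M_\p$, then some $\beta_i(u)\ne0$. Indeed, $M_\p$ is a $\QQ(x)$-vector space by (L), so there is a $\Z Q$-linear $\pi:M\to\QQ(x)$ with $\pi(u)\ne0$. The cocycle \eqref{eq:cocycle} with $t=x$ is nonzero at $u$. Its restriction to $G_W$ is an equivariant homomorphism, hence a $\QQ(x)$-combination of the $\beta_i$.

\emph{Step 2: a submodule on which the $\beta_i$ are jointly injective.} For a suitable $c>0$, each $W'\in\mathcal W\setminus\{W\}$ has an element $y_{W'}\in G_{W'}$ that is congruent to $X:=x^c$ modulo $G_W$. As $M_0$ has dimension at most $1$, it is annihilated by a nonzero $h_0\in\Z[X]$. Put
\[
N_W=h_0^2\prod_{W'\ne W}(y_{W'}-1)\,M .
\]
By (L), the module $\p\prod(y_{W'}-1)M$ vanishes at all primes of dimension $2$, so it lies in $M_0$. Hence $h_0\prod(y_{W'}-1)M$ is a module over $\Z Q/\p=\Z[x^{\pm1}]$. Its torsion submodule lies in $M_0$ and is annihilated by $h_0$. So $N_W$ is a torsion-free $\Z[x^{\pm1}]$-module. By Step 1, $(\beta_1,\dots,\beta_l)$ is injective on $N_W$. Moreover $(N_W)_\p=M_\p$, and the $\beta_i$ vanish on $N_{W'}$ for $W'\ne W$.

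\emph{Step 3: short elements of $N_W$.} Write $h_0^2=h(X)(X-1)^{s_0}$ with $h(1)\ne0$. Let $y_1,\dots,y_s$ be a list consisting of $s_0+1$ copies of $X$ and two copies of each $y_{W'}$. Then
\begin{equation}\label{eq:spare}
h\prod_{i\ne j}(y_i-1)\,M\subset N_W\qquad\text{for every }j.
\end{equation}
Fix one basis element $a$, and let $\beta$ be the corresponding functional. Say that an element of $N_W$ \emph{realizes} $v$ if $\beta$ maps it to $\kappa v$ and the other $\beta_i$ vanish on it. We claim that if $u$ has cost $\ell$, then $hu$ is realized by an element of length $O(\ell)$.

For a word $g_1\cdots g_k$ and integers $w_1,\dots,w_k$ we have
\begin{equation}\label{eq:ruled}
\prod_{i}(a^{w_i}g_ia^{-w_i})\cdot(g_1\cdots g_k)^{-1}=\sum_i g_1\cdots g_{i-1}\cdot[a^{w_i},g_i]\in M .
\end{equation}
If the letters come from a fixed finite set, this element has length $O(k+|w_1|+\sum|w_{i+1}-w_i|)$. Also $[a^w,g]=\langle w\rangle[a,g]$, where $\langle w\rangle\in\Z Q$ does not depend on $g$. Finally, $\beta_i([a^w,g])=w(1-\bar g)\beta_i(a)$, where $\bar g$ is the image of $g$ in $\langle x\rangle$.

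Let $u=\sum c_iE(p_i,b_i)$ be a representation of cost $\ell$. For $\epsilon\in\{0,1\}^s$, convert the path $(p_i,b_i)$ into a word. A step $p\mapsto p+\sigma$, where $\sigma=\pm1$, becomes $X^\sigma$. A step $b\mapsto b+\sigma$ becomes $y_1^{\sigma\epsilon_1}\cdots y_s^{\sigma\epsilon_s}$. Give all letters of the $i$-th step the weight $w_i=c_0+\dots+c_{i-1}$. Let $e$ be the sum over $\epsilon$ of the elements \eqref{eq:ruled}, taken with signs $(-1)^{s-|\epsilon|}$. Then $|e|\lesssim\ell$.

A step of the first kind, taken from $(p,b)$ with weight $w$, contributes $\langle w\rangle X^p\prod_i(y_i^b-1)[a,X^\sigma]$ to $e$. A step of the second kind contributes
\[
\langle w\rangle X^p\sum_j\ \prod_{i<j}(y_i^{b+\sigma}-1)\cdot y_j^b\cdot\prod_{i>j}(y_i^b-1)\,[a,y_j^\sigma].
\]
So $he\in N_W$ by \eqref{eq:spare}. Telescoping within each step, summing by parts, and using $E(0,0)=0$, we get
\[
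\beta(e)=\kappa\sum_iw_i\big(E(p_{i-1},b_{i-1})-E(p_i,b_i)\big)=\kappa u .
\]
The other functionals vanish on $a$, and hence on $e$. Since $|he|\lesssim\ell$, the claim is proved.

Now choose $P_1,P_2\in\Z[X]$ such that $P_1h+P_2(X-1)^s=\kappa'$ is a positive integer. Let $u\in h(X-1)^s\Z[X^{\pm1}]$ have norm at most $R$ and exponents in $[-R,R]$. Then
\[
\kappa'u=h\cdot P_1u+(X-1)^s\cdot P_2u .
\]
The first term is realized with length $O(R)$, by the claim and Lemma~\ref{lem:diff} after a shift by $X^{R}$. The second is realized by $P_2u\prod_{i\ge2}(y_i-1)[y_1,a]$. This element lies in $N_W$ by \eqref{eq:spare}, and has length $O(R)$ by \eqref{eq:tour}.

Let $N'_W$ be the submodule of those $e\in N_W$ for which every $\beta_i(e)$ lies in $\kappa\kappa'h(X-1)^s\Z[x^{\pm1}]$. Treat each $i$, and each residue class of exponents modulo $c$, separately. By the injectivity in Step 2 we conclude: if $e\in N'_W$ and all $\beta_i(e)$ have norm and exponents bounded by $R$, then $|e|\lesssim R$.

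\emph{Step 4: conclusion.} Put $N=\sum_WN'_W$ and $H=G/N$. We have $N_{\p_W}=M_{\p_W}$ for all $W\in\mathcal W$, so $H$ has Krull dimension at most $1$. Let $\Psi:G\to H\times(\Z\wr\Z)^k$ combine the quotient map with all the maps of Step 1. It is injective by Step 2.

Suppose that $|\Psi(g)|\le R$. Choose $g'\in gN$ with $|g'|\lesssim R$, and write $g'^{-1}g=\sum_We_W$ with $e_W\in N'_W$. The images of this element in $\Z\wr\Z$ have length $O(R)$. So their lamp configurations have norm and exponents $O(R)$. By Steps 2 and 3, each $|e_W|\lesssim R$. Hence $|g|\lesssim R$.
\end{proof}

\subsection{The main characterization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv)$\Rightarrow$(v) follow from \S\ref{sec:prelim}. Theorem~\ref{thm:nec} gives (v)$\Rightarrow$(L), and Theorem~\ref{thm:suff} gives (L)$\Rightarrow$(i).

Assume (i), and let $G_0$ be the finite index subgroup. The module $[G_0,G_0]$ embeds in the direct sum of the commutator subgroups of the projections of $G_0$. The summand coming from $H$ has dimension at most $1$, because condition (ii) of Theorem~\ref{thm:type} passes to subgroups. Every other nonzero summand is annihilated by some $\p_W$. So $G_0$ satisfies (L).

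By Theorem~\ref{thm:suff}, $G$ embeds quasi-isometrically into a product of a group of Krull dimension at most $1$ and finitely many copies of $\Z\wr\Z$. The $\frac12$-snowflake of the first factor embeds into Hilbert space by Theorem~\ref{thm:type}. The group $\Z\wr\Z$ embeds into $L_1$ (compare \cite{NP08}). To see this, record the lamp configuration in $\ell_1$, and record its restrictions to the two sides of the lamplighter as vertices of two trees. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tri}]
Suppose that $\Theta(G)$ is neither $(0,1)$ nor empty. It contains $(0,\frac12]$ by Theorem~\ref{thm:main}. It contains nothing else, since $G$ contains the Hamming cubes by Theorem~\ref{thm:type}.

In this case (L) holds and some $\p_W$ lies in the support. So $M$ is not torsion. By Step 1 in the proof of Theorem~\ref{thm:suff}, the abelianization of $G_W$ has infinite rank. If $G$ were finitely presented, then by Bieri and Strebel \cite{BS} the solvable group $G_W\rtimes\Z$ would be an ascending HNN extension of a finitely generated subgroup of $G_W$. Then $G_W$ would be an increasing union of subgroups with a bounded number of generators, and its abelianization would have finite rank.
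\end{proof}

\section{Characterization of finitely presented metabelian groups that embed into $L_1$}\label{sec:L1}

It remains to embed the factors of the third kind in Proposition~\ref{prop:structure}.

\begin{lemma}\label{lem:L1}
Let $Q=\Z^d$ act on $V=\R^D$ by $e^{\lambda(q)}u(q)$, with $\lambda\ne0$ and $u$ unipotent. Then every countable subset of $V\rtimes Q$ embeds quasi-isometrically into $L_1$.
\end{lemma}

\begin{proof}
Generate the group by the unit ball of $V$ and a basis of $Q$. Some element of $Q$ contracts $V$. So, up to multiplicative and additive constants,
\[
d((v,q),(v',q'))\asymp|q-q'|+\log\big(1+\|e^{-\lambda(q)}u(q)^{-1}(v-v')\|\big).
\]
Also $\|u(q)\|\lesssim(1+|q|)^D$. We use $q$ as one coordinate of the embedding. It then suffices to find a Lipschitz map into $L_1$ with the required lower bound on pairs with $q=q'$. By taking an ultralimit, it is enough to do this for pairs at distance at most an arbitrary given number, with uniform constants.

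Fix a large integer $K$. For each level $0\le k\le K$, partition $Q$ into cubes of side $4^k$, with a uniform random shift. For each such cube, with corner $q_0$, and each $j\in\Z$, partition $V$ into cells by applying $e^ju(q_0)$ to a randomly shifted unit grid. Attach a fair bit to each \emph{label} $(k,\text{cube},j,\text{cell})$. All choices are independent.

For $c\in\Z$ and $z=(v,q)$, define $h_K=c$ and $h_{k-1}=h_k-2^k(1+b_k)$. Here $b_k$ is the bit of the level $k$ label whose cube contains $q$, whose integer is $h_k$, and whose cell contains $v$. Let $F(z)=\mathbf 1\{h_{-1}>\lambda(q)\}$. We regard $F(z)$ as a function on the product of $\Z$, with counting measure, and the probability space. Differences of these functions are integrable.

For fixed $z$, the bits $b_k$ are independent and fair, and independent of the partitions. So $h_k$ is distributed according to counting measure. Moreover $h_k-h_{-1}$ is uniform on the integers of $[2^{k+1}-1,2^{k+2}-2]$.

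Let $z,z'$ be adjacent. The part of the measure space where they read the same labels contributes $O(1)$ to $\|F(z)-F(z')\|_1$. Elsewhere, let $k$ be the highest level at which their labels differ, and let $j$ be their common value of $h_k$. Then $F(z)\ne F(z')$ requires
\[
2^{k+1}-O(1)\le j-\lambda(q)\le2^{k+2}+O(1).
\]
For such $j$, an edge in $Q$ is cut at level $k$ with probability at most $4^{-k}$. An edge in $V$ is cut with probability $O(4^{kD}e^{-2^{k+1}})$. There are $O(2^k)$ values of $j$, so the sum over $k$ is bounded independently of $K$. Thus $F$ is Lipschitz.

Now let $z=(v,q)$ and $z'=(v',q)$ satisfy $\|e^{-\lambda(q)}u(q)^{-1}(v-v')\|=e^\ell$, where $\ell$ is large and $\ell\le2^K$. Choose $k$ with $2^{k+3}\le\ell<2^{k+4}$. At all levels up to $k$, and for all $j\le\lambda(q)+2^{k+2}$, the points $v$ and $v'$ lie in different cells. Indeed, their distance in grid coordinates is $\gtrsim e^{2^{k+2}}4^{-kD}$.

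Condition on the partitions and on the bits above level $k$. Suppose that $h_k(z)-\lambda(q)$ lies in $[\frac52\,2^k,\frac72\,2^k]$. Then $F(z)$ and $F(z')$ depend on disjoint sets of the remaining bits, and $F(z)=1$ has probability in $[\frac18,\frac78]$. Hence $\|F(z)-F(z')\|_1\gtrsim2^k\gtrsim\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L1}]
If $G$ embeds into $L_1$, then $\frac12\in\Theta(G)$. By hypothesis and Corollary~\ref{cor:tri}, $\Theta(G)=(0,1)$. So $G$ has Krull dimension at most $1$. A simply connected nilpotent Lie group that embeds quasi-isometrically into $L_1$ is abelian, by \cite{EG}, which extends the theorem of Cheeger and Kleiner \cite{CK}. This proves (ii).

Conversely, under (ii) the group $\mathcal N$ of Proposition~\ref{prop:structure} is abelian. Euclidean spaces and trees embed into $L_1$, and Lemma~\ref{lem:L1} handles the remaining factors. The assertion about torsion commutator subgroups follows from Corollary~\ref{cor:tri} and the last sentence of Proposition~\ref{prop:structure}.
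\end{proof}

\end{document}
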